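\documentclass{article}

\usepackage{fullpage}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage[utf8]{inputenc}

\newcommand{\myparagraph}[1]{\paragraph{#1.}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newsavebox{\mybox}
\newenvironment{problem}[1]
{\begin{center}\begin{lrbox}{\mybox}\begin{minipage}{0.96\columnwidth}\textsc{#1}\\}
{\end{minipage}\end{lrbox}\fbox{\usebox{\mybox}}\end{center}}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sub}{\subseteq}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}

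\title{A Polynomial Bound in Shirshov's Height Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Shirshov's height theorem states that a word over $\ell$ letters which is not $n$-divisible is a product of at most $h(n,\ell)$ powers of words shorter than $n$.
We prove that $h(n,\ell)=\Oh(\ell n^{34}\log^{10}n)$.
This is the first polynomial bound we know of: the estimate of Belov and Kharitonov (2012) is $\ell n^{\Oh(\log n)}$, while the lower bound is $\Omega(\ell n^2)$.
As a consequence, the height of an $\ell$-generated algebra with a polynomial identity of degree $n$ is linear in $\ell$ and polynomial in $n$.

The proof is elementary.
As in data structures for minimal suffix queries, a suffix is described by its rank in a short list of separators, and the list needs little repair when text is prepended.
We combine such lists with weighted medians and a second-moment potential.
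\end{abstract}

\section{Introduction}

The height theorem of Shirshov~\cite{Shirshov} is a classic result on unavoidable regularities in words and one of the basic tools in the theory of algebras with polynomial identities; see~\cite{Lothaire,DrenskyFormanek}.
A word is \emph{$n$-divisible} if it contains $n$ consecutive fragments in strictly decreasing lexicographic order.
An identity of degree $n$ rewrites such a word in terms of smaller ones, so the algebra is spanned by words that are not $n$-divisible.
Shirshov showed that these words are piecewise periodic, with a number of pieces independent of their length.
This solves the Kurosh problem for algebras with a polynomial identity and shows that finitely generated algebras of this kind have polynomial growth.

The number of pieces governs the quantitative form of these results, which leads to the following question.

\begin{problem}{Height Problem}
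Estimate the smallest number $h(n,\ell)$ such that every word over $\ell$ letters which is not $n$-divisible can be written as $u_1^{e_1}\cdots u_h^{e_h}$ with $h\le h(n,\ell)$ and $|u_i|<n$ for all $i$.
\end{problem}

\noindent
Shirshov's argument gave only a recursive bound.
Kolotov~\cite{Kolotov} made it doubly exponential, Belov~\cite{Belov} exponential, and Belov and Kharitonov~\cite{BK} quasi-polynomial: $h(n,\ell)\le \ell n^{\Oh(\log n)}$.
Algebras of generic matrices give $h(n,\ell)=\Omega(\ell n^2)$ for $\ell\ge 2$; see~\cite{BK}.
To our knowledge, the upper bound has not been improved since, and it has remained open whether the height is polynomial.
We show that it is (Theorem~\ref{thm:main}):
\[
h(n,\ell)\le 2^{61}\,\ell\, n^{34}\ceil{\log n}^{10}.
\]
We made no attempt to optimize the constant or the exponent.

The main work goes into an extremal problem on sorted suffixes.
A sequence of words of length $k$ has \emph{width} at most $p$ if, for every $j$, their suffixes starting at position $j$ contain no strictly decreasing subsequence of length $p+1$.

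\begin{problem}{Width Problem}
Estimate the largest number of pairwise distinct words of length $k$ over $\ell$ letters that form a sequence of width at most $p$.
\end{problem}

\noindent
A recursion on the length, like the one in~\cite{BK}, loses a factor $p^{\Oh(1)}$ at each of $\Theta(\log k)$ levels.
This is where the quasi-polynomial estimate comes from.
We prove the bound $\ell(kp)^{\Oh(1)}$ (Theorem~\ref{thm:width}).

Our method resembles Kociumaka's data structure for minimal suffixes and rotations of substrings~\cite{Kociumaka}.
The latter uses a lemma of I et al.~\cite{I}: which suffix of $v$ is smallest after appending a word $w$ depends only on the rank of $w$ in a short sorted list of separators.
The key step of~\cite{Kociumaka} is that this description can be maintained while text is prepended to $v$, by creating at most one new candidate suffix and discarding some old ones.
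Our scheme is similar, although none of the lemmas of~\cite{I,Kociumaka} is invoked.
For every position $j$ we classify the suffixes by their rank among five separators.
The list for $j$ is inherited from the list for $j+1$, with two separators inserted and two discarded if necessary.
We repeat this in rounds inside each class, while cutting the sequence of words into ever shorter blocks.
After $\Oh(\log(kp))$ rounds, in at least half of the blocks, the class at position $j$ determines the class at position $j+1$ \emph{for all $j$ at once}.
The class at position $1$ then determines the whole word, and there are only polynomially many classes.

\myparagraph{Applications}
Our bound applies to every $\ell$-generated algebra with an identity of degree $n$ over a field, and to algebras over commutative rings with a monic multilinear identity.
It also gives a polynomial form of Shirshov's lemma: every word longer than $\ell d\, n^{\Oh(1)}$ is $n$-divisible or contains a $d$-th power.
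The bound in~\cite{BK} for this statement is $\ell (nd)^{\Oh(\log(nd))}$.
Polynomial estimates in the Kurosh problem follow.

\myparagraph{Related work}
Covering a partial order by few chains was introduced to this area by Latyshev~\cite{Latyshev}.
Belov and Kharitonov~\cite{BK} applied it to suffixes and counted how often their prefixes change along the chains; we take both ideas from them.
The passage from counting substrings to bounding the height uses standard periodicity arguments.
Passing a few separators from one sorted list to its neighbor is also the principle of fractional cascading~\cite{CG}.
For nil algebras over infinite fields, Domokos~\cite{Domokos} obtained a polynomial bound on the nilpotency index, with a much smaller exponent than ours, from invariant theory of matrices.
That result concerns the identity $x^n=0$ and does not bound the height of words.

\myparagraph{Outline of the paper}
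Section~\ref{sec:prelim} fixes the notation and relates divisibility to width.
In Section~\ref{sec:splits} we introduce splits and prove the lemma on prepending a letter.
Section~\ref{sec:width} solves the \textsc{Width Problem} up to a polynomial, first for two letters and then for any alphabet.
The height bound is derived in Section~\ref{sec:height}, and its consequences in Section~\ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

Words are over a totally ordered alphabet of size $\ell$, and logarithms are binary.
The length of a word $W$ is $|W|$.
A \emph{fragment} $W[i..j]$ is the occurrence of the word $W[i]\cdots W[j]$ at position $i$.
The lexicographic order is denoted by $\prec$.
We write $u\gg v$ if $u\succ v$ and $v$ is not a prefix of $u$.
This relation is transitive, and it is preserved when arbitrary words are appended to $u$ and $v$.

An integer $q$, $1\le q\le |W|$, is a \emph{period} of $W$ if $W[i]=W[i+q]$ whenever both sides are defined.
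The only external result needed for the height bound is the periodicity lemma.

\begin{lemma}[Fine and Wilf~\cite{FW}]\label{lem:fw}
If a word of length at least $q+q'$ has periods $q$ and $q'$, then it has period $\gcd(q,q')$.
\end{lemma}

\myparagraph{Divisibility}
A word $W$ is \emph{$n$-divisible} if $W=W_0W_1\cdots W_n$ with $W_1\gg W_2\gg\cdots\gg W_n$; here $W_0$ may be empty.
We assume $n\ge2$ throughout.
Another common definition only requires that every non-trivial permutation of $W_1,\ldots,W_n$ makes the word smaller.
Our condition implies that one, so our upper bounds hold under both definitions.

\begin{fact}\label{fct:div}
If $W$ has $n$ pairwise disjoint fragments of equal length which, read from left to right, satisfy $F_1\succ\cdots\succ F_n$, then $W$ is $n$-divisible.
\end{fact}
\begin{proof}
Cut $W$ just before each $F_i$, and let $W_i$ be the piece starting with $F_i$.
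Since the lengths are equal, $F_i\gg F_{i+1}$, and hence $W_i\gg W_{i+1}$.
\end{proof}

\myparagraph{Width and colors}
Let $x_1,\ldots,x_N$ be words of length $k$.
We call a position $j\in\{1,\ldots,k\}$ a \emph{column}, and we put $s_j(t)=x_t[j..k]$.
The sequence has \emph{width at most $p$} if there are no column $j$ and indices $t_1<\cdots<t_{p+1}$ with $s_j(t_1)\succ\cdots\succ s_j(t_{p+1})$.
This property is inherited by subsequences.
Fact~\ref{fct:div}, applied to the suffixes in one column, gives the following.

\begin{observation}\label{obs:width}
In a word that is not $n$-divisible, pairwise disjoint fragments of length $k$, listed from left to right, form a sequence of width at most $n-1$.
\end{observation}

We use width through a well-known special case of Dilworth's theorem.

\begin{fact}\label{fct:colors}
The sequence has width at most $p$ if and only if for every column $j$ there is a coloring $c_j:\{1,\ldots,N\}\to\{1,\ldots,p\}$ such that $t<t'$ and $c_j(t)=c_j(t')$ imply $s_j(t)\preceq s_j(t')$.
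\end{fact}
\begin{proof}
If the width is at most $p$, let $c_j(t)$ be the largest length of a strictly decreasing subsequence of $s_j(1),\ldots,s_j(t)$ ending with $s_j(t)$.
Then $t<t'$ and $s_j(t)\succ s_j(t')$ imply $c_j(t')>c_j(t)$.
Conversely, given the colorings, the members of a strictly decreasing subsequence have distinct colors.
\end{proof}

\section{Combinatorics of splits}\label{sec:splits}

In this section we fix a sequence $x_1,\ldots,x_N$ of words of length $k$ and width at most $p$, together with the colorings $c_j$ of Fact~\ref{fct:colors}.
We also fix an interval $B\sub\{1,\ldots,N\}$ and a partition of $B$ into consecutive intervals $B_1,\ldots,B_b$.

For sets of indices $S,S'$, we write $S<_jS'$ if $s_j(t)\prec s_j(t')$ for all $t\in S$ and $t'\in S'$.
A family of sets is \emph{$j$-ordered} if it can be listed as $S_1,S_2,\ldots$ so that $S_a<_jS_{a'}$ whenever $a<a'$.
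Prepending a common letter does not affect comparisons:

\begin{observation}\label{obs:prepend}
Let $j<k$, and suppose that the letter $x_t[j]$ is the same for all $t\in S$.
Then for $A,A'\sub S$ we have $A<_jA'$ if and only if $A<_{j+1}A'$.
\end{observation}

The next definition describes a classification of suffixes by their rank among five separators.

\begin{definition}
A \emph{$j$-split} of a set $S$ is a sequence $(S^1,\ldots,S^6)$ of pairwise disjoint, possibly empty sets with union $S$, such that $S^a<_jS^{a'}$ whenever $a<a'$.
The sets $S^a$ are its \emph{parts}.
The \emph{weight} $w_j(S)$ is the number of distinct colors $c_j(t)$ with $t\in S$.
\end{definition}

A set cut both by a split and by the intervals $B_\beta$ may fall into $6b$ pieces.
A single color, however, moves monotonically through the parts and through the intervals.
Hence, for large $b$, the weight in a typical interval hardly exceeds the original weight.

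\begin{lemma}\label{lem:growth}
Let $\cU$ be a family of subsets of $B$, each equipped with a $j$-split. Put
\[
w(\cU)=\sum_{U\in\cU}w_j(U)
\qquad\text{and}\qquad
w^\beta(\cU)=\sum_{U\in\cU}\sum_{a=1}^{6}w_j(U^a\cap B_\beta).
\]
Then
\begin{enumerate}[(a)]
\item\label{it:first} $\sum_{\beta=1}^b w^\beta(\cU)\le (b+5)\,w(\cU)$,
\item\label{it:second} $\sum_{\beta=1}^b w^\beta(\cU)^2\le (b+35)\,w(\cU)^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $w=w(\cU)$.
Fix $U\in\cU$ and a color occurring in $U$; there are $w$ such pairs.
Scan the indices of this color in $U$ in increasing order.
Their suffixes $s_j(t)$ do not decrease, so the number of the part containing $t$ does not decrease either.
Thus it changes at most five times.
The number of parts in which the color occurs inside $B_\beta$ is at most one plus the number of changes between two indices that both lie in $B_\beta$.

Summing over all $w$ pairs, we get $w^\beta(\cU)\le w+e_\beta$ for some $e_\beta\ge0$ with $\sum_\beta e_\beta\le 5w$.
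This proves~(\ref{it:first}). Moreover,
\[
\sum_\beta (w+e_\beta)^2\le bw^2+2w\sum_\beta e_\beta+\Big(\sum_\beta e_\beta\Big)^2\le (b+10+25)\,w^2,
\]
which proves~(\ref{it:second}).
\end{proof}

\subsection{Prepending a letter}

We want the classes of column $j$ to refine those of column $j+1$.
The following quantity measures how far one class is from this goal.

\begin{definition}\label{def:defect}
Let $j<k$, let $\cP$ be a family of pairwise disjoint sets, and let $U_1,\ldots,U_q$ be the members of $\cP$ that intersect a set $S$.
The \emph{defect} of $S$ with respect to $\cP$ is
\[
\delta_j(S,\cP)=
\begin{cases}
0 & \text{if } q\le 1,\\
\big(w_{j+1}(U_1)+\cdots+w_{j+1}(U_q)\big)^2 & \text{if } q\ge2.
\end{cases}
\]
\end{definition}

Note that a non-zero defect is at least $4$.
The lemma below is the heart of the proof.
It says that column $j$ can catch up with column $j+1$ even while the latter is being split further, and without using more parts than column $j+1$ does.
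The last point is what lets us apply it to all columns in the same round.

\begin{lemma}\label{lem:prepend}
Let $j<k$, and let $\cP$ be a $(j+1)$-ordered partition of $B$ whose members are equipped with $(j+1)$-splits.
Let $\cP'$ consist of the non-empty sets $U^a\cap B_\beta$ with $U\in\cP$, $1\le a\le 6$, and $1\le\beta\le b$.
If $S\sub B$ is non-empty and the letter $x_t[j]$ is the same for all $t\in S$, then $S$ has a $j$-split such that
\[
\sum_{a=1}^{6}\sum_{\beta=1}^{b}\delta_j(S^a\cap B_\beta,\cP')\le \frac{b+35}{2}\,\delta_j(S,\cP).
\]
\end{lemma}
\begin{proof}
By Observation~\ref{obs:prepend}, it suffices to construct a $(j+1)$-split of $S$.
Let $U_1<_{j+1}\cdots<_{j+1}U_q$ be the members of $\cP$ that intersect $S$.

If $q=1$, we inherit the split of $U_1$ by setting $S^a=S\cap U_1^a$.
Each set $S^a\cap B_\beta$ intersects at most one member of $\cP'$, so the left-hand side is zero.

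Now let $q\ge2$.
We use the notation $w(\cdot)$ and $w^\beta(\cdot)$ of Lemma~\ref{lem:growth} for column $j+1$.
Put $\lambda=w(\{U_1,\ldots,U_q\})$, so that $\delta_j(S,\cP)=\lambda^2$.
Let $m$ be the smallest index with $w(\{U_1,\ldots,U_m\})\ge\lambda/2$, and define
\[
\cL=\{U_1,\ldots,U_{m-1}\},\qquad M=U_m,\qquad \cR=\{U_{m+1},\ldots,U_q\}.
\]
Then $w(\cL)\le\lambda/2$ and $w(\cR)\le\lambda/2$.
Let $L$ and $R$ be the unions of the sets in $\cL$ and in $\cR$, respectively.

We inherit the split of $M$ and add two separators, which cut off $L$ and $R$.
To make room for them, we merge either the first three or the last three parts of $M$.
Put
\[
y_\beta=\sum_{a=1}^{3}w_{j+1}(M^a\cap B_\beta)
\qquad\text{and}\qquad
z_\beta=\sum_{a=4}^{6}w_{j+1}(M^a\cap B_\beta).
\]
We have $y_\beta+z_\beta=w^\beta(\{M\})$, so Lemma~\ref{lem:growth}(\ref{it:second}) gives
\[
\sum_\beta y_\beta^2+\sum_\beta z_\beta^2\le (b+35)\,w(\{M\})^2.
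\]
Suppose that $\sum_\beta y_\beta^2\le\sum_\beta z_\beta^2$; the other case is symmetric, with $M^4,M^5,M^6$ merged instead.
We define the parts of $S$ as the intersections of $S$ with
\[
L,\qquad M^1\cup M^2\cup M^3,\qquad M^4,\qquad M^5,\qquad M^6,\qquad R,
\]
in this order. This is a $(j+1)$-split of $S$.

For $a\in\{3,4,5\}$, the set $S^a\cap B_\beta$ intersects at most one member of $\cP'$, so its defect is zero.
Every member of $\cP'$ that intersects $S^1\cap B_\beta$ has the form $U^a\cap B_\beta$ with $U\in\cL$.
Hence, the defect of $S^1\cap B_\beta$ is at most $w^\beta(\cL)^2$.
In the same way, the defects of $S^2\cap B_\beta$ and $S^6\cap B_\beta$ are at most $y_\beta^2$ and $w^\beta(\cR)^2$.
Summing over $\beta$ and applying Lemma~\ref{lem:growth}(\ref{it:second}) to $\cL$ and $\cR$, we bound the left-hand side by
\[
(b+35)\Big(w(\cL)^2+\tfrac12\,w(\{M\})^2+w(\cR)^2\Big).
\]
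Each of $w(\cL)$, $\frac12 w(\{M\})$, and $w(\cR)$ is at most $\lambda/2$, so this is at most
\[
(b+35)\cdot\frac{\lambda}{2}\cdot\big(w(\cL)+w(\{M\})+w(\cR)\big)=\frac{b+35}{2}\,\lambda^2.\qedhere
\]
\end{proof}

\section{Counting words of small width}\label{sec:width}

We treat the \textsc{Width Problem} in two steps.
For binary words we iterate Lemma~\ref{lem:prepend} with $b=245$.
In one round the number of blocks grows by a factor of $245$, the total weight by at most $b+5=250$, and the total defect by at most $(b+35)/2=140$.
Larger alphabets are then reduced to the binary one.

\subsection{Binary alphabet}

Let $x_1,\ldots,x_N$ be binary words of length $k$ forming a sequence of width at most $p$, and suppose that $245^r$ divides $N$.
For $0\le i\le r$, we cut $\{1,\ldots,N\}$ into $245^i$ intervals of equal length, called \emph{$i$-blocks}.
For $i<r$, every $i$-block is the union of $245$ consecutive $(i+1)$-blocks.

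\begin{lemma}\label{lem:rounds}
For every $i$, $0\le i\le r$, there are partitions $\cP_1^i,\ldots,\cP_k^i$ of $\{1,\ldots,N\}$ into non-empty sets with the following properties:
\begin{enumerate}[(a)]
\item\label{it:letter} every $S\in\cP_j^i$ lies within one $i$-block, and the letter $x_t[j]$ is the same for all $t\in S$;
\item\label{it:order} the members of $\cP_j^i$ within any one $i$-block form a $j$-ordered family;
\item\label{it:weight} $\sum_{S\in\cP_j^i}w_j(S)\le 2p\cdot 250^i$ for $1\le j\le k$;
\item\label{it:defect} $\sum_{S\in\cP_j^i}\delta_j(S,\cP_{j+1}^i)\le 8p^2\cdot 140^i$ for $1\le j<k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\cP_j^0$ group the indices according to the letter $x_t[j]$.
This partition is $j$-ordered and has at most two members, each of weight at most $p$.
Thus every defect is at most $(2p)^2$, and all four properties hold for $i=0$.

Suppose that the partitions are constructed for some $i<r$.
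We treat each $i$-block $B$ separately, taking its $(i+1)$-blocks as $B_1,\ldots,B_{245}$.
We choose $j$-splits for the members of $\cP_j^i$ inside $B$ in the order $j=k,k-1,\ldots,1$.
For $j=k$, we give each $S$ the trivial split $(S,\emptyset,\ldots,\emptyset)$.
For $j<k$, the members of $\cP_{j+1}^i$ inside $B$ already have their splits, and by~(\ref{it:order}) they form a $(j+1)$-ordered partition $\cP$ of $B$.
By~(\ref{it:letter}), Lemma~\ref{lem:prepend} applies to every $S\in\cP_j^i$ inside $B$, and we use the split that it provides.
Finally, we let $\cP_j^{i+1}$ consist of all non-empty sets $S^a\cap B_\beta$, over all $i$-blocks $B$ and all $S\in\cP_j^i$ inside $B$.

Property~(\ref{it:letter}) is inherited by subsets.
Two members of $\cP_j^{i+1}$ in the same $(i+1)$-block come from different members of $\cP_j^i$ or from different parts of one $j$-split, which gives~(\ref{it:order}).
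Property~(\ref{it:weight}) follows from Lemma~\ref{lem:growth}(\ref{it:first}).
For~(\ref{it:defect}), note that the family $\cP'$ in Lemma~\ref{lem:prepend} consists precisely of the members of $\cP_{j+1}^{i+1}$ inside $B$, and that sets outside $B$ do not affect the defect of a subset of $B$.
Hence, the sum of the defects grows by a factor of at most $(245+35)/2=140$.
\end{proof}

\begin{theorem}\label{thm:binary}
A sequence of pairwise distinct binary words of length $k$ and of width at most $p$ has fewer than $1250\,p\,(4kp^2)^{10}$ members.
\end{theorem}
\begin{proof}
Let $r\ge1$ be the smallest integer with $(7/4)^r\ge 4kp^2$.
Discard fewer than $245^r$ words, so that the number $N$ of the remaining ones is divisible by $245^r$.
We claim that $N\le 4p\cdot250^r$.
We may assume that $N>0$ and apply Lemma~\ref{lem:rounds} with $i=r$.

Call an $r$-block \emph{clean} if $\delta_j(S,\cP_{j+1}^r)=0$ for every $j<k$ and every $S\in\cP_j^r$ inside the block.
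A non-zero defect is at least $4$.
By~(\ref{it:defect}), the number of blocks that are not clean is therefore at most
\[
2kp^2\cdot140^r\le \tfrac12\,(7/4)^r\cdot140^r=\tfrac12\cdot245^r.
\]
Thus at least $N/2$ indices lie in clean blocks.

Inside a clean block, every member of $\cP_j^r$ with $j<k$ is contained in a member of $\cP_{j+1}^r$.
Hence, a set $S\in\cP_1^r$ in such a block is contained in a member of $\cP_j^r$ for every $j$.
By~(\ref{it:letter}), the words $x_t$ with $t\in S$ agree in all columns.
The words are pairwise distinct, so $S$ is a singleton.
It follows that $\cP_1^r$ has at least $N/2$ members.
Each of them has positive weight, so~(\ref{it:weight}) yields $N/2\le 2p\cdot250^r$, as claimed.

The original sequence thus has fewer than $4p\cdot250^r+245^r\le 5p\cdot250^r$ members.
Since $250<(7/4)^{10}$, the minimality of $r$ gives $250^{r-1}\le (7/4)^{10(r-1)}<(4kp^2)^{10}$, and the bound follows.
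\end{proof}

\subsection{Arbitrary alphabets}

Only the relative order of the letters within a column matters.
We cut the sequence into pieces in which each column uses few letters, and then we replace these letters by their ranks, written in binary.

\begin{theorem}\label{thm:width}
A sequence of pairwise distinct words of length $k$ over $\ell$ letters and of width at most $p$ has at most
\[
D(k,p,\ell):=2^{31}\,\ell\,k^{11}p^{22}\ceil{\log(p+1)}^{10}
\]
members.
\end{theorem}
\begin{proof}
Take the colorings $c_j$ of Fact~\ref{fct:colors}.
Along the indices of one color of $c_j$, the letter $x_t[j]$ does not decrease, so it changes at most $\ell-1$ times.
For all columns and colors, cut the sequence just before every index at which such a change occurs.
This produces at most $kp(\ell-1)+1\le kp\ell$ pieces.
Within one piece, $c_j(t)$ determines $x_t[j]$, and in particular column $j$ uses at most $p$ letters.

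Fix a piece and let $g=\ceil{\log(p+1)}$.
Replace every letter by the $g$-bit representation of its rank among the letters used in its column within the piece, with the most significant bit first.
We obtain pairwise distinct binary words of length $kg$.
Suffixes that start at the beginning of a code compare exactly as the original suffixes did.

Consider a binary column that lies within the code of column $j$, and let $t<t'$ be indices of the piece with $c_j(t)=c_j(t')$.
The two binary words have the same code in column $j$, and $s_j(t)\preceq s_j(t')$.
Hence, their suffixes starting in the chosen binary column are in non-decreasing order too.
By Fact~\ref{fct:colors}, the binary sequence has width at most $p$.

Applying Theorem~\ref{thm:binary} to every piece, we bound the number of words by
\[
kp\ell\cdot1250\,p\,(4kgp^2)^{10}=1250\cdot4^{10}\,\ell\,k^{11}p^{22}g^{10}.
\]
It remains to note that $1250\cdot4^{10}<2^{31}$.
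\end{proof}

\section{Bounding the height}\label{sec:height}

Let $W$ be a word over $\ell$ letters which is not $n$-divisible, and put $p=n-1$.
Write $W=Z_1\cdots Z_sZ'$ with $|Z_t|=p$ for all $t$ and $|Z'|<p$.
We call an index $t\in\{1,\ldots,s\}$ \emph{regular} if $2\le t\le s-3$ and the word $Z_tZ_{t+1}Z_{t+2}$ has a period at most $p$.
All other indices are \emph{irregular}.
We show that irregular indices are rare and that the stretches between them are periodic.

\begin{lemma}\label{lem:irregular}
There are at most $5p\,D(5p,p,\ell)+4$ irregular indices.
\end{lemma}
\begin{proof}
At most four indices violate $2\le t\le s-3$.
For every other irregular index $t$, consider the fragment $V_t=Z_{t-1}Z_tZ_{t+1}Z_{t+2}Z_{t+3}$ of length $5p$.

The $n$ words $V_t[i..i+4p-1]$ with $1\le i\le p+1$ are pairwise distinct.
Indeed, if those starting at $i<i'$ were equal, then $V_t[i..i'+4p-1]$ would have period $i'-i\le p$.
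This fragment contains $V_t[p+1..4p]=Z_tZ_{t+1}Z_{t+2}$, so $t$ would be regular.

Now restrict $t$ to one residue class modulo $5$, so that the fragments $V_t$ are pairwise disjoint.
No word $V$ occurs $n$ times among them.
Otherwise, we could take the $i$-th largest of the $n$ distinct subwords of length $4p$ from the $i$-th occurrence of $V$, and $W$ would be $n$-divisible by Fact~\ref{fct:div}.
If we keep one occurrence of each word, we get a sequence of pairwise distinct words, whose width is at most $p$ by Observation~\ref{obs:width}.
By Theorem~\ref{thm:width}, it has at most $D(5p,p,\ell)$ members.
Thus each of the five residue classes contributes at most $p\,D(5p,p,\ell)$ indices.
\end{proof}

\begin{lemma}\label{lem:regular}
If $t,t+1,\ldots,t'$ are all regular, then $Z_t\cdots Z_{t'}$ has a period at most $p$.
\end{lemma}
\begin{proof}
For a regular index $a$, let $q_a\le p$ be the shortest period of $T_a=Z_aZ_{a+1}Z_{a+2}$.
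If $a$ and $a+1$ are regular, then $Z_{a+1}Z_{a+2}$ has periods $q_a$ and $q_{a+1}$ and length $2p\ge q_a+q_{a+1}$.
By Lemma~\ref{lem:fw}, it has period $q=\gcd(q_a,q_{a+1})$.
So $T_a$ contains a fragment of length $q_a$ that is a power of a word of length $q$.
As $q_a$ is a period of $T_a$, the whole of $T_a$ has period $q$, and hence $q_a=q$.
Symmetrically, $q_{a+1}=q$.

Therefore $q_t=\cdots=q_{t'}$.
Any two positions of $Z_t\cdots Z_{t'}$ at distance $q_t$ lie in a common fragment $T_a$ with $t\le a\le t'$, so they hold the same letter.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For all $n\ge2$ and $\ell\ge1$, every word over $\ell$ letters which is not $n$-divisible is a product of at most
\[
H(n,\ell):=2^{61}\,\ell\,n^{34}\ceil{\log n}^{10}
\]
powers of words shorter than $n$.
\end{theorem}
\begin{proof}
Let $I$ be the number of irregular indices.
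Each $Z_t$ with irregular $t$ is shorter than $n$, so it counts as one power, and so does $Z'$.
Every maximal interval $t,\ldots,t'$ of regular indices is followed by an irregular index, so there are at most $I$ such intervals.
By Lemma~\ref{lem:regular}, each of them satisfies $Z_t\cdots Z_{t'}=u^eu'$ with $|u'|<|u|\le p$, which gives at most two powers.
In total, by Lemma~\ref{lem:irregular}, the number of powers is at most
\[
3I+1\le 15p\,D(5p,p,\ell)+13=15\cdot5^{11}\cdot2^{31}\,\ell\,p^{34}\ceil{\log n}^{10}+13.
\]
Since $15\cdot5^{11}<2^{30}$, this does not exceed $H(n,\ell)$.
\end{proof}

\section{Applications}\label{sec:app}

The deductions in this section are standard; what is new is the size of the bounds.
A product of at most $H(n,\ell)$ powers with bases shorter than $n$ and exponents smaller than $d$ has length at most $(n-1)(d-1)H(n,\ell)$.
This gives a polynomial version of Shirshov's lemma.

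\begin{corollary}\label{cor:lemma}
Every word over $\ell$ letters of length greater than $(n-1)(d-1)H(n,\ell)$ is $n$-divisible or contains a fragment $u^d$ with $1\le|u|<n$.
\end{corollary}

Next, let $A$ be an associative algebra over a commutative ring, generated by $\ell$ elements.
We identify words with products of the generators.
Suppose that $A$ satisfies an identity of the form
\begin{equation}\label{eq:identity}
y_1y_2\cdots y_n=\sum_{\sigma\in S_n\setminus\{\mathrm{id}\}}\alpha_\sigma\,y_{\sigma(1)}y_{\sigma(2)}\cdots y_{\sigma(n)}.
\end{equation}
Over a field, every non-trivial polynomial identity of degree $n$ implies one of this form; see~\cite{DrenskyFormanek}.

\begin{theorem}\label{thm:algebra}
Let $A$ be an $\ell$-generated algebra satisfying~\eqref{eq:identity}.
\begin{enumerate}[(a)]
\item\label{it:span} $A$ is spanned by products of at most $H(n,\ell)$ powers of words shorter than $n$.
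\item\label{it:kurosh} If for every word $u$ with $1\le|u|<n$ the element $u^d$ is a linear combination of lower powers of $u$, then $A$ is spanned by words of length at most $(n-1)(d-1)H(n,\ell)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Order the words by length, and words of equal length lexicographically.
Let $W=W_0W_1\cdots W_n$ with $W_1\gg\cdots\gg W_n$.
For $\sigma\ne\mathrm{id}$, the smallest $i$ with $\sigma(i)\ne i$ satisfies $\sigma(i)>i$, so $W_i\gg W_{\sigma(i)}$.
Hence, \eqref{eq:identity} expresses $W$ as a combination of smaller words of the same length.
By induction, every word is a combination of words of the same length that are not $n$-divisible, and~(\ref{it:span}) follows from Theorem~\ref{thm:main}.

Under the assumption of~(\ref{it:kurosh}), a word containing $u^d$ with $1\le|u|<n$ is a combination of shorter words.
By Corollary~\ref{cor:lemma}, every word longer than the stated bound is therefore a combination of earlier words, and induction completes the proof.
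\end{proof}

Finally, we obtain a polynomial bound for nil rings that needs no assumption on the coefficients.
For algebras over infinite fields, the bound of Domokos~\cite{Domokos} is stronger.

\begin{corollary}
In an $\ell$-generated associative ring satisfying $x^n=0$, every product of more than $(n-1)^2H(n,\ell)$ elements is zero.
\end{corollary}
\begin{proof}
Inclusion--exclusion gives
\[
\sum_{\sigma\in S_n}y_{\sigma(1)}\cdots y_{\sigma(n)}=\sum_{J\sub\{1,\ldots,n\}}(-1)^{n-|J|}\Big(\sum_{i\in J}y_i\Big)^n=0,
\]
so the ring satisfies~\eqref{eq:identity} over $\mathbb{Z}$.
As in the proof of Theorem~\ref{thm:algebra}, every word is a combination of words of the same length that are not $n$-divisible.
If this length exceeds $(n-1)^2H(n,\ell)$, each of those words contains an $n$-th power by Corollary~\ref{cor:lemma}, and so it vanishes.
A product of more than $(n-1)^2H(n,\ell)$ elements is a combination of such long words.
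\end{proof}

For $\ell\ge2$, the growth of $h(n,\ell)$ in $n$ is now known to lie between $n^2$ and $n^{34+o(1)}$.
Determining the exponent remains open.

\begin{thebibliography}{99}

\bibitem{Belov}
A.~Ya. Belov.
Some estimations for nilpotence of nil-algebras over a field of an arbitrary characteristic and height theorem.
\emph{Communications in Algebra}, 20(10):2919--2922, 1992.

\bibitem{BK}
A.~Ya. Belov and M.~I. Kharitonov.
Subexponential estimates in Shirshov's theorem on height.
\emph{Sbornik: Mathematics}, 203(4):534--553, 2012.

\bibitem{CG}
B.~Chazelle and L.~J. Guibas.
Fractional cascading: I. A data structuring technique.
\emph{Algorithmica}, 1:133--162, 1986.

\bibitem{Domokos}
M.~Domokos.
Polynomial bound for the nilpotency index of finitely generated nil algebras.
\emph{Algebra \& Number Theory}, 12(5):1233--1242, 2018.

\bibitem{DrenskyFormanek}
V.~Drensky and E.~Formanek.
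\emph{Polynomial Identity Rings}.
Birkh\"auser, 2004.

\bibitem{FW}
N.~J. Fine and H.~S. Wilf.
Uniqueness theorems for periodic functions.
\emph{Proceedings of the American Mathematical Society}, 16(1):109--114, 1965.

\bibitem{I}
T.~I, Y.~Nakashima, S.~Inenaga, H.~Bannai, and M.~Takeda.
Faster Lyndon factorization algorithms for SLP and LZ78 compressed text.
In \emph{String Processing and Information Retrieval (SPIRE)}, 2013.

\bibitem{Kociumaka}
T.~Kociumaka.
Minimal suffix and rotation of a substring in optimal time.
In \emph{Combinatorial Pattern Matching (CPM)}, 2016.

\bibitem{Kolotov}
A.~Kolotov.
An upper estimate for the height in finitely generated algebras with identities (in Russian).
\emph{Sibirskii Matematicheskii Zhurnal}, 23(1):187--189, 1982.

\bibitem{Latyshev}
V.~N. Latyshev.
On Regev's theorem on identities in a tensor product of PI-algebras (in Russian).
\emph{Uspekhi Matematicheskikh Nauk}, 27(4):213--214, 1972.

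\bibitem{Lothaire}
M.~Lothaire.
\emph{Combinatorics on Words}, Chapter~7.
Addison-Wesley, 1983.

\bibitem{Shirshov}
A.~I. Shirshov.
On rings with identity relations (in Russian).
\emph{Matematicheskii Sbornik}, 43(85):277--283, 1957.

\end{thebibliography}

\end{document}
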